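\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue,linkcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{mainthm}{Theorem}
\renewcommand\themainthm{\Alph{mainthm}}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fact}[thm]{Fact}
\newtheorem{claim}{Claim}[thm]
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand\s{\subseteq}
\newcommand\br{\blacktriangleright}
\newcommand\rest{\mathbin\upharpoonright}
\newcommand\ve{\varepsilon}
\newcommand\fe{\mathfrak e}
\newcommand\fp{\mathfrak p}
\newcommand\fq{\mathfrak q}
\newcommand\fr{\mathfrak r}
\newcommand\ft{\mathfrak t}
\newcommand\fu{\mathfrak u}
\newcommand\fv{\mathfrak v}
\newcommand\fw{\mathfrak w}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cL{\mathcal L}
\newcommand\Coh{\mathbb C}
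\newcommand\clA{\mathsf A}
\newcommand\clB{\mathsf B}
\newcommand\zfc{\textsf{\textup{ZFC}}}
\DeclareMathOperator\dom{dom}
\DeclareMathOperator\cf{cf}
\DeclareMathOperator\col{Col}
\newenvironment{why}[1][Proof]{\proof[#1]\mbox{}}{\endproof}

\title[A basis for the linear orders of size $\aleph_2$]{A four element basis\\for the linear orders of size $\aleph_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
From a weakly compact cardinal, we obtain a model with a set $X$ of $\aleph_2$ many reals
such that every linear order of size $\aleph_2$ contains a copy of $\omega_2$, of $X$, or of the reverse of one of the two.
Thus Moore's Basis Theorem has a counterpart at $\aleph_2$, although Inamdar and Rinot showed that its key step has none.
The same can be arranged at any given $\aleph_n$ with $n\ge2$.

The model is an extension of Mitchell's by finite conditions that choose orientations generically.
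The chain condition comes from the Hales--Jewett theorem.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{The basis problem for linear orders}
A \emph{basis} for a class of linear orders is a subclass such that every member of the class contains a copy of a member of the subclass.
Finding a small basis is the model case of a rough classification theorem \cite{Tod98}.
Write $L^*$ for the reverse of $L$. By Ramsey's theorem, $\{\omega,\omega^*\}$ is a basis for the linear orders of size $\aleph_0$.
Building on work of Baumgartner \cite{Bau73}, Moore \cite{Moo06} derived from the Proper Forcing Axiom a five element basis for those of size $\aleph_1$.
It consists of $\omega_1$, $\omega_1^*$, a set of reals, a Countryman line and its reverse.

Inamdar and Rinot \cite{IR24} used Moore's theorem to test whether structures of size $\aleph_2$ can be classified in the same way, and their findings were negative.
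If $\aleph_2$-Aronszajn lines exist, then one of them has no Countryman subline.
A single special $\aleph_2$-Aronszajn tree yields $2^{\aleph_2}$ many lines, no two of which have a common suborder of size $\aleph_2$.

This leaves the question that lies behind the test: \emph{can the linear orders of size $\aleph_2$ have a finite basis?}
By the result just quoted, a model for a positive answer has no special $\aleph_2$-Aronszajn trees, so its $\aleph_2$ is Mahlo in $\mathsf L$ \cite{Jen72}.
By Sierpi\'nski's diagonal argument (see \cite{Bau82}), its continuum must then exceed $\aleph_2$, and this excludes the usual models of strong forcing axioms.
It must also have a finite basis for the sets of $\aleph_2$ many reals.

The last requirement is close to Baumgartner's problem of making all $\aleph_2$-dense sets of reals isomorphic.
Moore and Todor\v{c}evi\'c \cite{MT17} reduced that problem to a combinatorial principle.
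They also showed that a set of $\aleph_2$ many reals may fail to embed into its reverse in every outer model with the same $\aleph_2$.
A solution was announced by Neeman (see \cite{Lar17}), but the recent paper of Krueger \cite{Kru26} records the problem as unresolved.

\subsection{A basis theorem above $\aleph_1$}
We answer the question affirmatively.

\begin{mainthm}\label{thma}
If there is a weakly compact cardinal, then in some forcing extension there is a set $X$ of $\aleph_2$ many reals such that
$\{\omega_2,\omega_2^*,X,X^*\}$ is a basis for the class of all linear orders of size $\aleph_2$.
\end{mainthm}

As explained above, a large cardinal is necessary here. Theorem~\ref{thma} is the case $\mu=\theta$ of the following.

\begin{mainthm}\label{thmb}
Suppose that $\theta\le\mu<\kappa$, where $\theta$ is inaccessible, $\mu$ is regular and $\kappa$ is weakly compact.
In some forcing extension:
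\begin{itemize}
\item $\theta=\aleph_1$, all cardinals in $[\theta,\mu]$ are preserved, and $\kappa=\mu^+$;
\item for some set $X$ of $\kappa$ many reals, $\{\kappa,\kappa^*,X,X^*\}$ is a basis for the linear orders of size $\kappa$.
\end{itemize}
\end{mainthm}

The regularity of $\mu$ cannot be dropped. Shelah \cite[Chapter~II, 4.9]{She94} proved that for every singular $\mu$ there is an entangled sequence of $\cf(\mu)$ many linear orders of size $\mu^+$.
No two of these have a common suborder of size $\mu^+$, so every basis at $\mu^+$ is infinite.
Together with the theorems of Ramsey and Moore, this locates the first failure.

\begin{mainthm}\label{thmc}
Granted the consistency of a supercompact cardinal, $\aleph_{\omega+1}$ is the least regular cardinal $\kappa$
for which $\zfc$ refutes the existence of a finite basis for the linear orders of size $\kappa$.
\end{mainthm}

Let us describe the proof. Abraham, Rubin and Shelah \cite{ARS85} obtained a basis of the form $\{X,X^*\}$ for the sets of $\aleph_1$ many reals.
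In their models $X$ is \emph{increasing}: any uncountable family of disjoint tuples from $X$ has two members that compare in the same way in all coordinates.
To embed $X$ into a set $Y$ while keeping this property, one has to orient the points of $Y$ correctly.
Their method for making such choices, the preassignment of colours, is a diagonalization of length $\omega_1$, and it breaks down for larger sets.

We let the forcing choose the orientations.
A finite assignment of signs is allowed when every duplication of it can be completed to a condition that obeys the signs and is again allowed.
The chain condition is then built in, and the burden is to show that any assignments are allowed at all.
This is a problem in structural Ramsey theory, which we solve by the partite construction of Ne\v{s}et\v{r}il and R\"odl \cite{NR89}.
There are too many patterns of duplication for the countable chain condition.
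We therefore spread them over $\theta$ many levels, and make the inaccessible $\theta$ the new $\aleph_1$.
All of this is done over Mitchell's model \cite{Mit73}, and the same duplication property shows that sets of reals are the only orders that need attention.

\subsection{Organization of this paper}
Section~\ref{sec2} contains the finite combinatorics.

Section~\ref{sec3} introduces \emph{states}, the abstract patterns from which our conditions are drawn.

Section~\ref{sec4} is the core of the paper. There we construct the allowed assignments of signs and prove an abstract chain condition.

In Section~\ref{sec5}, we define the forcing. Section~\ref{sec6} embeds $X$ or $X^*$ into every set of $\kappa$ many reals,
and Section~\ref{sec7} reduces arbitrary linear orders to sets of reals. The main theorems are deduced in Section~\ref{sec8}.

\subsection{Notation and conventions}
The cardinals $\theta,\mu,\kappa$ are as in Theorem~\ref{thmb}. A set is \emph{small} iff it has size less than $\theta$.
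Stronger conditions are smaller.

\emph{Points} are ordinals that serve as indices for Cohen reals. We treat them as a separate sort, so that an injection $\pi$ defined on the points mentioned in an object $o$ yields a renamed object $\pi o$.
All notions in Sections \ref{sec2}--\ref{sec4} are invariant under renaming.
For a set $U$ of points, $\Coh(U)$ is the poset of finite partial functions from $U\times\omega$ to $2$.
It adds a real $c_\gamma$ for each $\gamma\in U$, which we regard as an element of the Cantor set in $\mathbb R$.

\section{Arrays}\label{sec2}

In this section, $\cL$ is a family of subsets of a set $U$ that contains $\emptyset$ and $U$ and is closed under finite intersections.

\begin{defn}
An \emph{array} is a finite nonempty family $P=\langle\pi_u\mid u\in I\rangle$ of injections with domain $U$ such that, for all $u,v\in I$:
\begin{itemize}
\item $\pi_u(z)=\pi_v(z')$ implies $z=z'$;
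\item the set $s_{uv}:=\{z\in U\mid\pi_u(z)=\pi_v(z)\}$ is in $\cL$.
\end{itemize}
The elements of $\bigcup_u\pi_u[U]$ are the \emph{points} of $P$. A set $S$ of points of $P$ is \emph{closed} iff all of its \emph{traces} $\pi_u^{-1}[S]$ are in $\cL$.
To \emph{double} $P$ over a closed set $S$ is to add the maps $h\circ\pi_u$, where $h$ fixes $S$ pointwise and sends the other points injectively to new ones.
An array is \emph{generated} iff it is obtained from an array with one member by repeatedly doubling, passing to subfamilies and renaming.
\end{defn}

Up to renaming, an array is determined by its matrix $\langle s_{uv}\mid u\neq v\rangle$.
For $s\in\cL$, the set $P[s]:=\bigcup_u\pi_u[s]$ is closed, since all of its traces equal $s$.
An \emph{$n$-fan over $s$} is an array $\langle\pi_k\mid k<n\rangle$ with $s_{kl}=s$ for all $k\neq l$.
We normally take its maps to fix $s$ pointwise.

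\begin{lemma}\label{gen}
\begin{enumerate}[(1)]
\item Finitely many copies of a generated array that share a closed set $S$, and are otherwise disjoint, form a generated array. In particular, fans are generated.
\item The product of two generated arrays, whose members are the maps $z\mapsto(\pi_u(z),\pi'_v(z))$, is generated. So is their disjoint union.
\item Suppose that $s\mapsto\hat s$ maps $\cL$ to another such family $\hat\cL$ and preserves binary intersections.
If $\langle s_{uv}\mid u\ne v\rangle$ is the matrix of a generated array, then so is $\langle\hat s_{uv}\mid u\ne v\rangle$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Double repeatedly over $S$ and discard the surplus.

(2) Induct on the generation of the second factor. Doubling it over $S$ doubles the product over the set of points whose second coordinate is in $S$.
The disjoint union is isomorphic to a subfamily of the product doubled over $\emptyset$.

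(3) Sets $s_u\in\cL$ are the traces of a closed set iff $s_u\cap s_{uv}=s_v\cap s_{uv}$ for all $u\neq v$.
Doubling over that set creates the new entries $s_u$ and $s_u\cap s_{uv}$. All of this is preserved by $s\mapsto\hat s$.
\end{proof}

A \emph{line} over a finite alphabet $\Sigma$ is a word $\omega\in(\Sigma\cup\{*\})^N$ in which $*$ occurs.
We write $\omega(u)$ for the result of substituting $u$ for $*$.

\begin{fact}[Hales--Jewett, \cite{HJ63}]\label{hj}
For every finite $\Sigma$ and $m<\omega$ there is a positive $N$ such that every $m$-colouring of $\Sigma^N$ is constant on $\{\omega(u)\mid u\in\Sigma\}$ for some line $\omega$.
\end{fact}

The next lemma is one step of the partite construction \cite{NR89}, carried out within the generated arrays.

\begin{lemma}\label{step}
Suppose that $P=\langle\pi_u\mid u\in I\rangle$ is generated, $t\in\cL$, $Z\s P[t]$ is closed, and $\Sigma\s I$ is a nonempty set with $\pi_u[t]\s Z$ for all $u\in\Sigma$.
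For every $m$, there is a generated array $P'$ that is a union of isomorphic copies $h_\omega P$ of $P$, called \emph{sheets}, such that:
\begin{enumerate}[(a)]
\item if $\omega\neq\omega'$ and $h_\omega(z)=h_{\omega'}(z')$, then $z,z'\in Z$, and either $z=z'$ or $z,z'\in\bigcup_{u\in\Sigma}\pi_u[t]$;
\item for every $m$-colouring of $\{\pi\rest t\mid\pi\in P'\}$, there is an $\omega$ for which the maps $h_\omega\circ\pi_u\rest t$ with $u\in\Sigma$ all have the same colour.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $N$ be given by Fact~\ref{hj} for $\Sigma$ and $m$. The power $P^N$ is indexed by $I^N$.
For each line $\omega$ over $\Sigma$, its subfamily $\langle\pi_{\omega(u)}\mid u\in I\rangle$ is isomorphic to $P$.
The set $Z'$ of points of $P^N$ with all coordinates in $Z$ is closed.
Take one copy of $P^N$ for each line $\omega$, with any two meeting in $Z'$, and keep from it only the subfamily given by $\omega$.
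These are the sheets, and their union $P'$ is generated.

A point common to two sheets lies in $Z'$, so in (a) we have $z,z'\in Z$.
If $\omega$ and $\omega'$ have $*$ in a common position, then $z=z'$.
Otherwise, each of $z,z'$ is a coordinate of the common point at a position where the other line has a letter from $\Sigma$. This proves (a).

For $w\in\Sigma^N$, the map $\pi_w\rest t$ has range in $Z'$, so it is the same in all copies of $P^N$.
It is coloured, since $w$ lies on some line. Now (b) follows from the choice of $N$.
\end{proof}

\begin{lemma}\label{marking}
Suppose that $\rho_k\s t_k\in\cL$ for each $k$ in a finite set $F$, and that $s_\tau\in\cL$ for each $\tau:F\to\{\pm1\}$.
Then there are a generated array $P$ and a closed set $S$ with the following property.
Given maps $\chi_k:\{\pi\rest t_k\mid\pi\in P\}\to\{\pm1\}$, there are $\pi\in P$ and $\tau$ such that $\pi^{-1}[S]=s_\tau$, and
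$\chi_k(\pi\rest t_k)=\tau(k)$ whenever $s_\tau\cap t_k=\rho_k$.
\end{lemma}
\begin{proof}
Start with the array of disjoint copies $\pi_\tau$, one for each $\tau$, and with $S:=\bigcup_\tau\pi_\tau[s_\tau]$. We treat each $k\in F$ in turn.
Given the current $P$ and $S$, let $\Sigma:=\{u\mid\pi_u^{-1}[S]\cap t_k=\rho_k\}$.
If $\Sigma\ne\emptyset$, apply Lemma~\ref{step} with $t:=t_k$, $Z:=P[t_k]$ and $m:=2$, and let $S':=\bigcup_\omega h_\omega[S]$.
By (a), the sheets agree about which of their common points come from $S$.
So $h_\omega^{-1}[S']=S$ for every $\omega$, and $S'$ is closed.

Given colourings of the final array, use (b) to descend through the construction.
We reach a copy of the initial pair in which each $\chi_k$ has a constant value $\tau(k)$ on the members $\pi_{\tau'}$ with $s_{\tau'}\cap t_k=\rho_k$.
The member $\pi_\tau$ of this copy is as required.
\end{proof}

The last lemma is a Ramsey theorem with control over intersections.
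As in \cite{HN19}, we run the partite construction over an object that is already Ramsey.

\begin{lemma}\label{clean}
For every generated array $B$ and every $m$, there is a generated array $P$ that is the union of a family $\mathcal B$ of isomorphic copies of $B$, such that:
\begin{itemize}
\item every $m$-colouring of the members of $P$ is constant on some $b\in\mathcal B$;
\item for $b\ne b'$ in $\mathcal B$, the points common to $b$ and $b'$ form a set $\pi[U]\cap\pi'[U]$, with $\pi\in b$ and $\pi'\in b'$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $I$ index $B$, let $N$ be given by Fact~\ref{hj} for $I$ and $m$, and let $R:=B^N$. Each line $\omega$ gives a copy $R_\omega$ of $B$ in $R$.
Note that:
\begin{itemize}
\item[$(\dagger)$] for $w\in I^N$, the points of $R_\omega$ that lie in $\pi_w[U]$ lie in the range of a single member of $R_\omega$.
\end{itemize}
Indeed, $\pi_{\omega(u)}$ will do, where $u$ is the letter of $w$ at a position where $\omega$ has $*$.

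A \emph{picture} consists of a generated array $P=\bigcup\mathcal B$ satisfying the second bullet, and a map $u\mapsto\bar u$ from its indices to $I^N$.
We require that $s_{uv}\s s_{\bar u\bar v}$, and that the map carry each $b\in\mathcal B$ isomorphically onto some $R_\omega$.
The first picture is the disjoint union of all the $R_\omega$.

We treat each $w\in I^N$ in turn. Given the current picture, apply Lemma~\ref{step} with $t:=U$, $\Sigma:=\{u\mid\bar u=w\}$, and the closed set $Z$ whose traces are the sets $s_{\bar uw}$.
Transfer $\mathcal B$ and $u\mapsto\bar u$ to every sheet.
If $u,v$ are in different sheets, then $s_{uv}\s s_{\bar uw}\cap s_{\bar vw}\s s_{\bar u\bar v}$.
Copies of $B$ in different sheets meet only in points that come from $Z$. By $(\dagger)$, such points of either copy lie in the range of a single member of that copy.
So the result is again a picture.

Given a colouring of the last picture, descend using (b) to a copy of the first picture in which the colour of $\pi_u$ depends only on $\bar u$. Then appeal to the choice of $N$.
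\end{proof}

\section{Systems and states}\label{sec3}

This section and the next take place in the ground model, and their notions are defined by a simultaneous recursion on a \emph{level} $j$.
An \emph{item} will be a description of a real. The definition is given in Definition~\ref{item}.
Until then, it suffices to know that a $j$-item $\iota$ has a \emph{universe} $t_\iota$ of at most $\beth_j$ many points, a \emph{root} $\rho_\iota\subsetneq t_\iota$, and a \emph{term} $y_\iota$.

\subsection{Systems}
A link offers a Cohen real $c_x$ a set of possible images under a monotone map.

\begin{defn}
For $j<\theta$, a \emph{$j$-link} is a tuple $\ell=(j,\ve,\eta,x,B)$. It has a \emph{sign} $\ve\in\{\pm1\}$ and two points, its \emph{label} $\eta$ and its \emph{source} $x$.
The set $B$ is nonempty and consists of at most $\beth_j$ many items of a level below $j$. These have a common root $\rho$, and are pairwise isomorphic by renamings that fix $\rho$ pointwise.
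The \emph{body} of $\ell$ is $\{x\}\cup\bigcup_{\iota\in B}(t_\iota\setminus\rho)$.
Two links are \emph{akin} iff they have the same level, sign, label and root, and their items are isomorphic over the root.

A set $E$ of links is \emph{thin} iff for all $j,\eta,z$, at most two $j$-links in $E$ have label $\eta$ and have $z$ in their body.
Let $E\rest s$ be the set of links in $E$ all of whose points are in $s$.
A set $s$ is \emph{$E$-closed} iff $E\rest s$ contains every link in $E$ whose label is in $s$ and whose body meets $s$.
\end{defn}

The links of our model will depend on the Cohen reals, so we work with names.

\begin{defn}
For $j\le\theta$, a \emph{$j$-system} is a triple $\fu=(U,\Gamma,a)$. Its \emph{universe} $U$ is a small set of points, and its \emph{Cohen part} $a$ is in $\Coh(U)$.
Furthermore, $\Gamma$ is a small $\Coh(U)$-name for a set of ground model links of levels below $j$ with points in $U$, and $a$ forces that $\Gamma$ is thin.
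We identify systems whose names are forced by $a$ to be equal.

We let $(U',\Gamma',a')\le(U,\Gamma,a)$ iff $U\s U'$, $a\s a'$, and $a'$ forces that $U$ is $\Gamma'$-closed and $\Gamma'\rest U=\Gamma$.
A set $s\s U$ is \emph{closed} in $\fu$ iff $\fu$ extends a system with universe $s$ and Cohen part $a\rest s$. That system is denoted by $\fu\rest s$.
For $i\le j$, the $i$-system $\fu^{<i}$ is obtained by omitting the links of levels $\ge i$.
\end{defn}

\begin{lemma}\label{sys}
\begin{enumerate}[(1)]
\item The closed sets of a system include $\emptyset$ and the universe, and they are closed under finite intersections. They remain closed in extensions.
A subset of a closed set $s$ is closed in $\fu$ iff it is closed in $\fu\rest s$.
\item Let $\fu_k=(U_k,\Gamma_k,a_k)$ be finitely many $j$-systems such that $a:=\bigcup_ka_k$ is a function.
Suppose that, once each $a_k$ is replaced by $a\rest U_k$, every $U_k\cap U_l$ is closed in both $\fu_k$ and $\fu_l$, with the same restriction.
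Then the \emph{sum} $(\bigcup_kU_k,\bigcup_k\Gamma_k,a)$ is a system that extends every $\fu_k$.
A subset of its universe that meets every $U_k$ in a closed set is closed in the sum.
\item In a $j$-system with $j<\theta$, every set of size $\le\beth_j$ is covered by a closed set of size $\le\beth_j$, the restriction to which has a name of size $\le\beth_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The only point to note is this: if, below $a$, a statement is decided by the coordinates in $s$ and also by those in $s'$, then it is decided by those in $s\cap s'$.

(2) Argue below $a$. If a link of $\Gamma_l$ has its label and a point of its body in $U_k$, then it lies inside $U_k\cap U_l$, and so it belongs to $\Gamma_k$.
Hence the union is thin, and each $U_k$ is closed with the right restriction. The last assertion holds because every link of the sum is in some $\Gamma_k$.

(3) For all $i<j$ and all $\eta,z$ in the set, fix a countable maximal antichain below $a$ that decides which $i$-links have label $\eta$ and have $z$ in their body.
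Add the points of the antichain and of these links, and repeat $\omega$ times.
\end{proof}

By (1), Section~\ref{sec2} applies to the family $\cL$ of closed sets of a system $\fu$.
By (2), the copies $\pi_u\fu$ in an array have a sum, in which the closed sets of the array are closed.
A \emph{frame} for the array is any system that extends all the $\pi_u\fu$ and has the same Cohen part as their sum.
Unlike the sum, a frame may have links that run between different copies.

\subsection{States}
There are four types of \emph{atoms}:
\begin{itemize}
\item \emph{Cohen atoms}, which are the elements of Cohen conditions and count as lying below every level;
\item \emph{collapse atoms} $(j,n,\xi)$ of level $j$, where $n<\omega$ and $\xi<\beth_j$;
\item \emph{sign atoms} $(\iota,\ve)$ of level $j$, where $\iota$ is a $j$-item and $\ve\in\{\pm1\}$;
\item \emph{edges} $(\ell,\iota)$ of level $j$, where $\ell$ is a $j$-link and $\iota$ is one of its items.
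\end{itemize}

A \emph{term} $y$ is a set of pairs $(r,J)$, where $r$ is a finite set of atoms and $J$ is a nonempty rational open interval.
Reflecting the intervals gives the term $-y$. We regard $c_\gamma$ as a term in the obvious way.
A set $p$ of atoms \emph{locates} $y$ in $J$ iff $(r,J)\in y$ for some $r\s p$.
We write $p\vdash y<y'$ iff $p$ locates $y$ and $y'$ in intervals $J$ and $J'$, respectively, with $J$ entirely to the left of $J'$.
We say that $p$ \emph{compares} $y$ and $y'$ iff $p\vdash y<y'$ or $p\vdash y'<y$.
The two sides of a comparison are witnessed separately, so for any renamings $\psi,\psi'$,
\begin{equation}\label{box}
p\vdash y<y'\quad\text{implies}\quad\psi p\cup\psi'p\vdash\psi y<\psi'y'.
\end{equation}

The next definition refers to families $\cG_i$ that are constructed in Section~\ref{sec4}.

\begin{defn}\label{state}
For $j\le\theta$, a \emph{$j$-state} is a pair $\fp=(\fu,p)$. Here $\fu=(U,\Gamma,a)$ is a $j$-system, and $p$ is a finite set of atoms of levels below $j$, with points in $U$, whose Cohen atoms form $a$.
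Let $\fp^{<i}$ be the result of omitting all links and atoms of levels $\ge i$, and let $\sigma_i^p$ be the set of sign atoms of level $i$ in $p$.
We require that for every $i<j$:
\begin{enumerate}[(S1)]
\item the collapse atoms of level $i$ in $p$ form a partial function from $\omega$ to $\beth_i$;
\item $(\fp^{<i},\sigma^p_i)\in\cG_i$;
\item if $(\ell,\iota)\in p$ is an edge of level $i$ with sign $\ve$ and source $x$, then $a\Vdash\ell\in\Gamma$, $a$ mentions $x$, and $(\iota,\ve)\in p$;
\item if $(\ell,\iota)\neq(\ell',\iota')$ are edges of level $i$ in $p$ whose links are akin, with sign $\ve$ and sources $x,x'$,
then, possibly after interchanging the two, $p\vdash c_x<c_{x'}$ and $p\vdash\ve y_\iota<\ve y_{\iota'}$.
\end{enumerate}
We let $(\fv,q)\le(\fu,p)$ iff $\fv\le\fu$ and $q\supseteq p$.
\end{defn}

The sets of atoms of states $\fp,\fq,\fr$ are always denoted by $p,q,r$. Terminology for systems is applied to states through their systems.

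\begin{defn}\label{item}
For $j<\theta$, a \emph{$j$-item} is a tuple $\iota=(j,\ft,\rho,y)$ such that:
\begin{itemize}
\item $\ft$ is a $j$-system with universe $t$, and $\rho\subsetneq t$ is closed in $\ft$;
\item $y$ is a term whose atoms have levels below $j$ and points in $t$;
\item $t$, $y$ and the name of $\ft$ have size $\le\beth_j$;
\item there is a frame $\fw_\iota$ for a $2$-fan $\langle\pi_0,\pi_1\rangle$ of $\ft$ over $\rho$ such that every $j$-state that extends $\fw_\iota$ has an extension that compares $\pi_0y$ and $\pi_1y$.
\end{itemize}
The item \emph{occurs} in any $j$-state that extends $\ft$.
\end{defn}

\begin{defn}
A \emph{signed $j$-state} is a pair $(\fp,\sigma)$, where $\fp$ is a $j$-state and $\sigma$ maps finitely many $j$-items that occur in $\fp$ to $\{\pm1\}$.
A family $\cH$ of signed $j$-states is \emph{rich} iff it is invariant under renaming, and:
\begin{enumerate}[(R1)]
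\item $(\fp,\sigma)\in\cH$ iff every $\fq\le\fp$ has an extension $\fr$ with $(\fr,\sigma)\in\cH$;
\item if $(\fp,\sigma)\in\cH$ and $\sigma'\s\sigma$, then $(\fp,\sigma')\in\cH$;
\item for every $\fp$ and every finite set $F$ of $j$-items that occur in $\fp$, there are $\fq\le\fp$ and $\sigma:F\to\{\pm1\}$ with $(\fq,\sigma)\in\cH$.
\end{enumerate}
\end{defn}

A rich family is closed under extending the state, and it contains every pair $(\fp,\emptyset)$. Each $\cG_j$ will be rich.

\begin{lemma}\label{basic}
Let $\fp$ be a $j$-state.
\begin{enumerate}[(1)]
\item Suppose that $i\le j$, that $\fq\le\fp^{<i}$ is an $i$-state, and that $\fv$ is a $j$-system with Cohen part $b$.
If $\fv$ extends the system of $\fp$ and $\fv^{<i}$ extends that of $\fq$, then $(\fv,p\cup q\cup b)$ is a $j$-state.
One such $\fv$ is obtained by adding to the system of $\fq$ the links of $\fp$ of levels $\ge i$.
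\item If $s$ is closed in $\fp$ and contains the points of $p$, then $\fp\rest s$ is a $j$-state.
If, moreover, $(\fp,\sigma)\in\cG_j$ and $s$ contains the points of $\sigma$, then $(\fp\rest s,\sigma)\in\cG_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Verify Definition~\ref{state} level by level, using that each $\cG_{i'}$ is closed under extending the state.

(2) We induct on $j$. The first assertion follows from the second at lower levels.
For the second, let $\fq\le\fp\rest s$, and rename the points of $\fq$ outside $s$ so that they are not in $\fp$.
By (1), the sum of the systems of $\fp$ and $\fq$, with the atoms $q$, is a common extension of $\fp$ and $\fq$. Now apply (R1).
\end{proof}

\section{Choosing the signs}\label{sec4}

Let $\fp$ be a $j$-state and let $P$ be an array of copies of $\fp$.
A $j$-state $\fr$ \emph{carries $P$ in a frame $\fv$} iff it extends $\fv$ and every $\pi_u\fp$. When no frame is mentioned, the sum is meant.
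We say that $\fr$ \emph{respects} a set $d$ of atoms \emph{along} a fan $\langle\pi_k\mid k<n\rangle$ over $s$ iff for all $k<l<n$:
\begin{itemize}
\item $r\vdash c_{\pi_k(\gamma)}<c_{\pi_l(\gamma)}$ for every $\gamma\notin s$ that is mentioned in a Cohen atom of $d$;
\item $r\vdash\ve\pi_ky_\iota<\ve\pi_ly_\iota$ for every sign atom $(\iota,\ve)\in d$ with $t_\iota\cap s=\rho_\iota$.
\end{itemize}

\begin{defn}
For a family $\cH$ of signed $j$-states, consider the following properties of a signed $j$-state $(\fp,\sigma)$.
\begin{description}
\item[$\clA(\cH)$] For every generated array $P$ of copies of $\fp$ and every frame $\fv$ for it, some $\fr$ carries $P$ in $\fv$ and has $(\fr,\bigcup_u\pi_u\sigma)\in\cH$.
\item[$\clB(\cH)$] For every fan of copies of $\fp$, some $\fr$ carries it, respects $p\cup\sigma$ along it, and has $(\fr,\bigcup_k\pi_k\sigma)\in\cH$.
\end{description}
\end{defn}

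These unions are functions, since $\pi_u\iota=\pi_v\iota'$ implies $\iota=\iota'$. The next theorem closes the recursion.

\begin{thm}\label{signs}
For every $j<\theta$, there is a rich family $\cG_j$ all of whose members satisfy $\clA(\cG_j)$ and $\clB(\cG_j)$.
\end{thm}

We first draw a consequence of the theorem at earlier levels.

\begin{lemma}\label{carry}
Suppose that $j\le\theta$ and that $\cG_i$ is as in Theorem~\ref{signs} for all $i<j$. Let $\fp$ be a $j$-state.
\begin{enumerate}[(1)]
\item Every fan of copies of $\fp$ is carried by a state that respects $p$ along it.
\item Every generated array of copies of $\fp$ is carried by some state in any given frame.
\end{enumerate}
\end{lemma}
\begin{proof}
Both assertions are clear if $p$ has only Cohen atoms, so assume otherwise.

(1) Let the fan be over $s$, and let $i$ be the highest level of an atom of $p$.
Apply $\clB(\cG_i)$ to $(\fp^{<i},\sigma^p_i)$. To the resulting $i$-state, add the links of levels $\ge i$ and the atoms of level $i$ of all the $\pi_k\fp$.
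Only (S4) at level $i$ needs an argument.
Suppose that $k<l$ and that $\pi_k(\ell,\iota)\ne\pi_l(\ell',\iota')$ are edges whose links are akin.
Then their label and root lie in $s$, and $\ell$ is akin to $\ell'$.

$\br$ If $(\ell,\iota)\neq(\ell',\iota')$, use (S4) for $\fp$ together with \eqref{box}.

$\br$ Otherwise, $\ell$ does not lie inside $s$. As $s$ is closed and contains the label, it misses the body of $\ell$.
So the source is not in $s$, and $t_\iota\cap s=\rho_\iota$. By (S3), both comparisons hold because the atoms of $p$ are respected.

(2) We induct on the generation of the array $P$. First note that some $j$-state $\fr$ carries some array $P'\supseteq P$.
This is clear if $P$ has one member, and it follows from the induction hypothesis if $P$ is a subfamily of an earlier array.
If $P$ is the double of $P_0$ over $S$, take a state that carries $P_0$. As $S$ is closed in that state, we may apply (1) to a $2$-fan of it over $S$.

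Now let $\fv$ be a frame for $P=\langle\pi_u\mid u\in I\rangle$, and let $U$ be the universe of $\fp$.
The map $s\mapsto P'[s]$ sends closed sets of $\fp$ to closed sets of $\fr$ and preserves intersections.
By Lemma~\ref{gen}(3), there is a generated array $\langle\psi_u\mid u\in I\rangle$ of copies of $\fr$ with matrix $\langle P'[s_{uv}]\mid u\neq v\rangle$.
Observe that $\pi_u[U]\cap P'[s_{uv}]=\pi_u[U]\cap\pi_v[U]$.
We may therefore arrange that $\psi_u$ fixes $\pi_u[U]$ pointwise and sends all other points outside $\fv$.
Then $\fv$ and the systems of the $\psi_u\fr$ have a sum $\fv'$, which is a frame for $\langle\psi_u\mid u\in I\rangle$.

Let $i$ be the highest level of an atom of $r$. Apply $\clA(\cG_i)$ to $(\fr^{<i},\sigma^r_i)$, this array, and the frame $(\fv')^{<i}$.
To the resulting $i$-state, add the links of $\fv$ of levels $\ge i$ and the atoms of level $i$ of all the $\pi_u\fp$.
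At level $i$, (S1) and (S3) are clear, and (S2) holds by (R2).
An instance of (S4) concerns an edge of some $\pi_up$ and an edge of some $\pi_vp$.
It holds in $r$, so by \eqref{box} it holds in $\psi_ur\cup\psi_vr$, with witnesses of levels below $i$.
Thus we have a state that carries $P$ in $\fv$.
\end{proof}

Fix $j<\theta$, and assume Theorem~\ref{signs} below $j$.
For a rich family $\cH$, let $D_\clA(\cH)$ consist of all $(\fp,\sigma)$ such that $(\fq,\sigma)$ satisfies $\clA(\cH)$ for every $\fq\le\fp$.
Define $D_\clB(\cH)$ likewise.

\begin{lemma}\label{deriv}
Let $\cH$ be rich and let $\mathsf Z\in\{\clA,\clB\}$. Then $D_{\mathsf Z}(\cH)$ is a subfamily of $\cH$ that satisfies \textup{(R1)} and \textup{(R2)}.
If it is not rich, then there are a state $\fp$ and a finite set $F$ of items occurring in $\fp$ such that $(\fp,\tau)$ fails $\mathsf Z(\cH)$ for every $\tau:F\to\{\pm1\}$.
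\end{lemma}
\begin{proof}
The inclusion follows from (R1) for $\cH$ by considering arrays with one member, and (R2) is inherited from $\cH$.

We claim that if $\fq\le\fp$ and $(\fq,\sigma)$ satisfies $\mathsf Z(\cH)$, then so does $(\fp,\sigma)$.
An array of copies of $\fp$ extends to an array of copies of $\fq$ with the same matrix, by using new points.
Fans become fans, and generated arrays remain generated by Lemma~\ref{gen}(3).
The sum of a given frame with the copies of $\fq$ is a frame for the new array, and a witness for it is a witness for the original.

The claim yields (R1). It also shows that a failure of $\mathsf Z(\cH)$ persists to extensions.
So, given a counterexample to (R3), we may extend it once for each $\tau$ to obtain the last assertion.
\end{proof}

\begin{lemma}\label{da}
If $\cH$ is rich, then so is $D_\clA(\cH)$.
\end{lemma}
\begin{proof}
Suppose not, and take $\fp$ and $F$ from Lemma~\ref{deriv}. For each $\tau$, let the array $B_\tau$ and the frame $\fv_\tau$ witness the failure for $(\fp,\tau)$.
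Let $B$ be the disjoint union of the $B_\tau$, and let $\fv$ be the disjoint sum of the $\fv_\tau$.
Let $P=\bigcup\mathcal B$ be given by Lemma~\ref{clean} for $B$ and $m:=2^{|F|}$.

Put a copy of $\fv$ on each $b\in\mathcal B$, using new points outside $b$.
Any two of these systems meet in a set of the form $\pi_u[s_{uv}]$, which is closed in both and on which they agree.
So their sum is a frame for $P$. By Lemma~\ref{carry}(2), some $\fr$ carries $P$ in this frame.
By (R3), we may assume that $(\fr,\sigma)\in\cH$ for some $\sigma$ with domain $\{\pi\iota\mid\pi\in P,\ \iota\in F\}$.

Colour $\pi\in P$ by the function $\iota\mapsto\sigma(\pi\iota)$. Some $b\in\mathcal B$ has a constant colour $\tau$.
By (R2), the copy of $B_\tau$ inside $b$ contradicts the choice of $B_\tau$ and $\fv_\tau$.
\end{proof}

Let $\cH_0$ be the family of all signed $j$-states, and let $\cH_1:=D_\clB(\cH_0)$.
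The next lemma finds a single choice of signs that works over all closed sets.

\begin{lemma}\label{base}
$\cH_1$ is rich.
\end{lemma}
\begin{proof}
Suppose not, and take $\fp$ and $F$ from Lemma~\ref{deriv}. For each $\tau$, let the failure for $(\fp,\tau)$ be witnessed by an $n_\tau$-fan over $s_\tau$.
Apply Lemma~\ref{marking} to the sets $t_\iota,\rho_\iota$ for $\iota\in F$ and to the sets $s_\tau$, obtaining $P$ and $S$.
Let $\fr$ carry $P$, so that $S$ is closed in $\fr$.
Call an item $\pi\iota$, with $\pi\in P$ and $\iota\in F$, \emph{loose} iff its universe meets $S$ exactly in its root.

\begin{claim}
For every $N$, some $\fq$ carries an $N$-fan $\langle\psi_k\mid k<N\rangle$ of $\fr$ over $S$, respects $r$ along it,
and compares $\psi_ky_\iota$ with $\psi_ly_\iota$ for every loose $\iota$ and all $k<l<N$.
\end{claim}
\begin{why}
Lemma~\ref{carry}(1) provides everything except the comparisons for the loose items. We obtain these one item at a time.
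Suppose that $\fq$ extends every $\psi_k\fr$, and that $\iota$ is loose. Let $\langle\varphi_k\mid k<N\rangle$ be a fan of $\fq$ over $S$.
For all $k<l$, put a copy of $\fw_\iota$ on the items $\varphi_k\psi_k\iota$ and $\varphi_l\psi_l\iota$, using new points otherwise.
Each such copy meets any other, and any $\varphi_{k'}\fq$, in the root of $\iota$ or in the universe of one of its two items.
So all of these systems have a sum, and it is a frame for $\langle\varphi_k\mid k<N\rangle$.

Take a state that carries the fan in this frame. By Definition~\ref{item}, it has an extension $\fq'$ that compares $\varphi_k\psi_ky_\iota$ with $\varphi_l\psi_ly_\iota$ for all $k<l$.
Replace $\fq$ by $\fq'$, and $\psi_k$ by $\varphi_k\circ\psi_k$.
The new maps again form a fan of $\fr$ over $S$, and by \eqref{box} all comparisons obtained earlier are retained.

After the last item, perform this step once more, with the sum of the $\varphi_k\fq$ as the frame.
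The union of the copies $\varphi_k\psi_k\fr$ is closed in that sum, so the final state carries the final fan.
\end{why}

Take $N$ large. By Ramsey's theorem, there are a set $H\s N$ of size $\max_\tau n_\tau$ and a sign $\ve_\iota$ for each loose $\iota$, such that
$q\vdash\ve_\iota\psi_ky_\iota<\ve_\iota\psi_ly_\iota$ for all $k<l$ in $H$.
For $\iota\in F$, let $\chi_\iota(\pi\rest t_\iota)$ be $\ve_{\pi\iota}$ if $\pi\iota$ is loose, and $1$ otherwise. Lemma~\ref{marking} now provides $\pi$ and $\tau$.
Any $n_\tau$ of the maps $\psi_k\circ\pi$ with $k\in H$ form a fan of $\fp$ over $s_\tau$.
The state $\fq$ carries this fan and respects $p\cup\tau$ along it, contrary to the choice of $s_\tau$ and $n_\tau$.
\end{proof}

It remains to make the signs that are respected along a fan agree with the signs that its members receive afterwards.

\begin{lemma}\label{db}
If $\cH\s\cH_1$ is rich, then so is $D_\clB(\cH)$.
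\end{lemma}
\begin{proof}
Suppose not, and take $\fp$, $F$, $s_\tau$ and $n_\tau$ as before, now witnessing failures of $\clB(\cH)$.
Let $m:=2^{|F|}$ and $N_m:=\max_\tau n_\tau$. Going downwards, choose $N_k$ so large that every $m$-colouring of $(N_k)^{k+1}$ is constant on a product of $k+1$ sets of size $N_{k+1}$.

For $k\le m$, we construct $\tau_k:F\to\{\pm1\}$, an array $P_k=\langle\pi_u\mid u\in(N_k)^k\rangle$ of copies of $\fp$, and a state $\fr_k$ that carries $P_k$, such that:
\begin{itemize}
\item $s_{uv}=\bigcap\{s_{\tau_l}\mid u(l)\neq v(l)\}$ for $u\neq v$;
\item for $l<k$, $\fr_k$ respects $p\cup\tau_l$ along every fan obtained by varying only the $l^{\text{th}}$ coordinate;
\item $(\fr_k,\bigcup_u\pi_u\tau_k)\in\cH$.
\end{itemize}
In an array as in the first bullet, the points of a subfamily indexed by a product $\prod_lH_l$ form a closed set, since its trace at $v$ is $\bigcap\{s_{\tau_l}\mid v(l)\notin H_l\}$.
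So a state that carries the array also carries such a subfamily.

For $k=0$, use (R3). Given stage $k<m$, recall that $\cH\s\cH_1$.
So some state carries an $N_k$-fan of $\fr_k$ over $P_k[s_{\tau_k}]$ and respects $r_k\cup\bigcup_u\pi_u\tau_k$ along it.
This state carries an array of copies of $\fp$, indexed by $(N_k)^{k+1}$, that satisfies the first two bullets.
By (R3), it has an extension $\fr_{k+1}$ with $(\fr_{k+1},\sigma)\in\cH$ for some $\sigma$ defined on all copies of the items of $F$.
Colour $u$ by the function $\iota\mapsto\sigma(\pi_u\iota)$. Pass to a product on which the colour has a constant value $\tau_{k+1}$, reindex it increasingly, and apply (R2).

Finally, fix $l<k\le m$ with $\tau_l=\tau_k$, and call this function $\tau$.
Vary the $l^{\text{th}}$ coordinate of $P_k$ over $n_\tau$ values. We get a fan over $s_\tau$ for which $\fr_k$ is as required by $\clB(\cH)$ for $(\fp,\tau)$.
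This contradicts the choice of $s_\tau$ and $n_\tau$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{signs}]
For $\alpha\ge1$, let $\cH_{\alpha+1}:=D_\clA(D_\clB(\cH_\alpha))$, and take intersections at limits.
The sequence is decreasing, and by the last three lemmas richness is maintained at successors.

At a limit $\delta$, (R1) and (R2) are immediate. Suppose that $\fp$ and $F$ violate (R3) for $\cH_\delta$.
For each $\tau:F\to\{\pm1\}$ in turn, find $\alpha_\tau<\delta$ with $(\fp,\tau)\notin\cH_{\alpha_\tau}$, and use (R1) to extend $\fp$ so that $(\fq,\tau)\notin\cH_{\alpha_\tau}$ for all $\fq\le\fp$.
The final $\fp$ violates (R3) at the largest $\alpha_\tau$, which is impossible.

Up to renaming there is only a set of signed $j$-states, so the sequence stabilizes at some $\cG_j$.
Then $\cG_j=D_\clA(D_\clB(\cG_j))\s D_\clB(\cG_j)\s\cG_j$, and hence $\cG_j=D_\clB(\cG_j)=D_\clA(\cG_j)$.
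\end{proof}

Say that $j$-states $\fp$ and $\fq$ \emph{merge} iff the union $a$ of their Cohen parts is a function and the following holds:
whenever a $j$-system $\fv$ with Cohen part $a$ extends both of their systems, some state extends $\fp$, $\fq$ and $\fv$.

\begin{cor}\label{merge}
Among any $\theta$ many $\theta$-states, there are two that merge. This remains true in extensions that add no small sequences.
\end{cor}
\begin{proof}
First consider $(\beth_{j+1})^+$ many $j$-states $\fp_\xi$, where $j<\theta$.
Choose closed sets $s_\xi$ of size $\le\beth_j$ that contain the points of $p_\xi$.
By the $\Delta$-system lemma and a count of isomorphism types, there are $\xi<\zeta$ such that $\fp_\xi\rest s_\xi$ and $\fp_\zeta\rest s_\zeta$ are isomorphic over $s_\xi\cap s_\zeta$.
In particular, their Cohen parts are compatible.
If $\fv$ is as in the definition, then $s_\xi\cap s_\zeta$ is closed in $\fv$, and hence in $\fp_\xi\rest s_\xi$.
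So the two restrictions form a fan with frame $\fv$, and Lemma~\ref{carry}(2) shows that $\fp_\xi$ and $\fp_\zeta$ merge.

Given $\theta$ many $\theta$-states $\fp_\xi$, thin them out to find $j<\theta$ such that, for $\xi<\zeta$, all levels of atoms of $p_\xi$ lie below all levels $\ge j$ of atoms of $p_\zeta$.
Choose $\xi<\zeta$ such that $\fp_\xi^{<j}$ and $\fp_\zeta^{<j}$ merge. Given $\fv$, merge these two in $\fv^{<j}$, and restore the other links of $\fv$.
By Lemma~\ref{basic}(1), we can add the remaining atoms of $p_\xi$, and then those of $p_\zeta$.
\end{proof}

\section{The forcing}\label{sec5}

Let $\lambda:=2^\kappa$. Let $\mathbb T$ consist of the functions $d$ on subsets of $[\mu,\kappa)$ of size less than $\mu$ such that each $d(\xi)$ is a nice $\Coh(\xi+1)$-name for a condition in $\col(\mu,\xi)$.
Mitchell's forcing $\mathbb M$ is the set $\Coh(\lambda)\times\mathbb T$, where $(a',d')\le(a,d)$ iff $a'\supseteq a$, $\dom(d')\supseteq\dom(d)$, and $a'\Vdash d'(\xi)\le d(\xi)$ for all $\xi\in\dom(d)$.
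Order $\mathbb T$ by identifying $d$ with $(\emptyset,d)$. We use the standard product analysis.

\begin{fact}[Mitchell \cite{Mit73}, Abraham \cite{Abr83}]\label{mitchell}
$\mathbb T$ is ${<}\mu$-closed and $\kappa$-cc, and $\mathbb M$ forces $\kappa=\mu^+$.
The identity is a projection from the product $\Coh(\lambda)\times\mathbb T$ onto $\mathbb M$.
Its quotient by a generic $H\s\mathbb M$ is equivalent to the suborder $\{d\mid(\emptyset,d)\in H\}$ of $\mathbb T$.
\end{fact}

Let $W$ be an $\mathbb M$-extension of $V$, and let $A$ be the induced generic for $\Coh(\lambda)$.
Thus $W\s V[C][A]$ for some $\mathbb T$-generic $C$. In $V[C]$ there are no new small sequences, $\theta$ is inaccessible, $\kappa$ is regular, and $\alpha^{<\theta}<\kappa$ for all $\alpha<\kappa$.
Links, systems, states and items are always those of $V$.

Given a set $E$ of links, call a $j$-system $(U,\Gamma,a)$ \emph{true} iff $U\s\lambda$, $a\in A$, $U$ is $E^{<j}$-closed, and $E^{<j}\rest U=\Gamma[A]$.
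Here $E^{<j}$ consists of the links in $E$ of levels below $j$. A state or an item is \emph{true} iff its system is.

\begin{lemma}\label{links}
In $W$, there is a thin set $E$ of links with points in $\lambda$ such that:
\begin{enumerate}[\textup{(E\arabic*)},label=\textup{(E\arabic*)}]
\item Suppose that $j$, $\ve$ and $\langle B_\xi\mid\xi<\kappa\rangle$ are such that the tuples $\ell_\xi^\eta:=(j,\ve,\eta,\xi,B_\xi)$ form a thin set of links with points in $\lambda$, for each $\eta<\lambda$.
Then for some $\eta$, the links in $E$ with label $\eta$ and source below $\kappa$ are exactly the $\ell_\xi^\eta$.
\item If $\fu$ is a true $\theta$-system with universe $U$, and $\fv\le\fu$ has a Cohen part whose restriction to $U$ is in $A$, then $\pi\fv$ is true for some $\pi\in V$ that fixes $U$ pointwise.
\item For all $\eta,z$, the set of links in $E$ that have label $\eta$ and have $z$ in their body is small.
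\end{enumerate}
\end{lemma}
\begin{proof}
As $\lambda^\kappa=\lambda$, we may list all potential instances of (E1) and (E2) in type $\lambda$ and treat them one by one.
At each step, call a point \emph{old} iff it is below $\kappa$, was mentioned at an earlier step, or is mentioned by the present instance.
There are fewer than $\lambda$ old points.

$\br$ For an instance of (E1), add its links with a new label $\eta$.

$\br$ For an instance of (E2), act only if its hypothesis holds for the links added so far.
A ground model partition of $\lambda$ into sets of size $\theta$ has a piece with no old points.
In $V$, choose infinitely many disjoint placements inside this piece of the points of $\fv$ outside $U$.
By the genericity of $A$, one of the resulting copies $\pi\fv$ has its Cohen part in $A$. Add the links of $\pi\fv$, as evaluated by $A$. This makes $\pi\fv$ true.

Each newly added link has a new label, or a body that consists of new points.
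So the truth of a system on old points is never altered, and the links with a given label and a given point in their body are all added at a single step.
The lemma follows.
\end{proof}

\begin{defn}
In $W$, let $\mathbb P$ be the set of all $p$ such that $(\fu,p)$ is a true $\theta$-state for some $\fu$, ordered by reverse inclusion.
\end{defn}

Fix an $\mathbb M$-name for a set as in Lemma~\ref{links}. In $V[C]$, it becomes a $\Coh(\lambda)$-name $\dot E$.
There, call a small $Z\s\lambda$ \emph{closed} iff it is forced to be $\dot E$-closed and $\dot E\rest Z$ is given by a small $\Coh(Z)$-name.
By (E3) and the proof of Lemma~\ref{sys}(3), every small set is covered by a closed one.
For a closed $Z$, let $\fe(Z)$ be the system $(Z,\dot E\rest Z,\emptyset)$. It belongs to $V$, and it is true.
For a finite set $p$ of atoms, let $\fe(Z,p)$ be the result of equipping $\fe(Z)$ with the atoms $p$ and the corresponding Cohen part. Set
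$$\mathbb Q:=\{p\mid\fe(Z,p)\text{ is a $\theta$-state for some closed }Z\},$$
ordered by reverse inclusion.

\begin{lemma}\label{true}
Let $\fp$ be a true $\theta$-state with universe $U$.
\begin{enumerate}[(1)]
\item Given a small family in $V$ of true systems, of points of $\lambda$ and of links in $E$, there is a true $\fq\le\fp$ that extends these systems at their respective levels, contains these points, and forces these links to be present.
All new atoms of $\fq$ are Cohen atoms.
\item Consider a property of states, defined in $V$ and invariant under renamings that fix $U$ pointwise.
If every state obtained from $\fp$ by adding Cohen atoms has an extension with this property, then $\fp$ has a true extension with this property.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $Z$ be a closed set that contains all points involved. The required relations between the name of $\fe(Z)$ and the given objects hold in $V[A\rest Z]$.
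So they are forced by some $b\in A\rest Z$ that extends the Cohen parts of the given systems, or at least forces them into the generic and hence contains them.
By Lemma~\ref{basic}(1), $\fe(Z,p\cup b)$ is as required.

(2) The restrictions to $U$ of the Cohen parts of such extensions form a set in $V$ that is dense below the Cohen part of $\fp$. So one of them is in $A$, and (E2) applies.
\end{proof}

\begin{lemma}\label{q}
In $V[C]$:
\begin{enumerate}[(1)]
\item $\mathbb Q$ embeds densely into $\Coh(\lambda)*\dot{\mathbb P}$;
\item if $Z$ is closed and a $\theta$-state $\fq$ extends $\fe(Z)$, then $\fe(Z',r)\le\pi\fq$ for some closed $Z'$, some $r\in\mathbb Q$ and some $\pi$ that fixes $Z$ pointwise;
\item $\mathbb Q$ is $\theta$-cc.
\end{enumerate}
\end{lemma}
\begin{proof}
If $b\in\Coh(\lambda)$ forces that a state $\fp$ is true, then $\fe(Z',p\cup b)$ is a state below $\fp$ for any large enough closed $Z'$.
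This shows that the map sending $p\in\mathbb Q$ to the pair of its Cohen part and $\check p$ has dense range, which gives (1). Together with (E2), it also gives (2).

For (3), take $\theta$ many states $\fe(Z_\xi,p_\xi)$. Two of them merge, by Corollary~\ref{merge}.
Merge them in the system given by a closed set that covers both, and apply (2).
\end{proof}

\begin{cor}\label{cards}
$\mathbb M*\dot{\mathbb P}$ is $\kappa$-cc, preserves all cardinals in $[\theta,\mu]$, and forces that $\theta=\aleph_1$ and $\kappa=\mu^+$. In $W$, $\mathbb P$ is $\theta$-cc.
\end{cor}
\begin{proof}
The forcing $\mathbb T*\dot{\mathbb Q}$ projects onto $\mathbb M*\dot{\mathbb P}$, so the chain conditions and the preservation follow from Fact~\ref{mitchell} and Lemma~\ref{q}.
By Lemma~\ref{basic}(1), collapse atoms may be added freely subject to (S1). So $\beth_j$ becomes countable for every $j<\theta$.
\end{proof}

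\section{Sets of reals}\label{sec6}

In this section we work in $W$. Let $X:=\{c_\xi\mid\xi<\kappa\}$.
A term $y$ is \emph{sound} for a $\mathbb P$-name $\dot y$ iff every $p\in\mathbb P$ that locates $y$ in an interval forces $\dot y$ to lie in that interval.

\begin{lemma}\label{items}
Suppose that $\mathbb P$ forces $\langle\dot y_\alpha\mid\alpha<\kappa\rangle$ to be an injective sequence of reals.
Then for every large enough $j<\theta$, there are $I\in[\kappa]^\kappa$ and true $j$-items $\langle\iota_\alpha\mid\alpha\in I\rangle$ such that:
\begin{itemize}
\item the items have a common root $\rho$, they are pairwise isomorphic over $\rho$, and their universes are disjoint outside $\rho$;
\item the term of $\iota_\alpha$ is sound for $\dot y_\alpha$.
\end{itemize}
\end{lemma}
\begin{proof}
For each $\alpha$ and $n$, fix a maximal antichain of conditions $r$, each forcing $\dot y_\alpha$ into a rational interval $J$ of length less than $2^{-n}$.
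Let $z_\alpha$ be the set of all these pairs $(r,J)$. As $\mathbb P$ is $\theta$-cc, we may pass to $\kappa$ many indices and assume that, for all large $j<\theta$, every $z_\alpha$ has size $\le\beth_j$ and only atoms of levels below $j$.
Fix such a $j$.

Move to $V[C]$, and fix $\Coh(\lambda)$-names for these objects and a condition $b\in A$ that forces all of the above.
Let $y_\alpha$ consist of the pairs $(b'\cup r,J)$, where $b'$ ranges over a maximal antichain among the extensions of $b$ that force $(r,J)\in\dot z_\alpha$.
Then $y_\alpha\in V$ is a term of size $\le\beth_j$.
The condition $b$ forces that $y_\alpha$ is sound for $\dot y_\alpha$, and that densely many conditions locate $y_\alpha$ in intervals as short as we wish.

By Lemma~\ref{sys}(3), there is a $j$-system $\ft_\alpha$ of size $\le\beth_j$, with Cohen part $b$, that contains the points of $y_\alpha$ and is a restriction of $\fe(Z,b)^{<j}$ for all large enough closed $Z$.
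For $\kappa$ many $\alpha$, the universes $t_\alpha$ form a $\Delta$-system with root $\rho$, and the pairs $(\ft_\alpha,y_\alpha)$ are isomorphic over $\rho$.
The root is closed, being an intersection of closed sets. It differs from $t_\alpha$, since the terms are distinct.

We check the last bullet of Definition~\ref{item} for $\iota_\alpha:=(j,\ft_\alpha,\rho,y_\alpha)$.
Take another of these indices $\beta$ and a large closed $Z$, and let $\fw$ be the system of $\fe(Z,b)^{<j}$. It is a frame for the fan formed by $\ft_\alpha$ and $\ft_\beta$.
Suppose that a $j$-state $\fp$ extends $\fw$, and add to $\fp$ the remaining links of $\fe(Z)$.
Force with $\Coh(\lambda)$ below the restriction to $Z$ of its Cohen part. By (E2), a copy of this state over $Z$ is true.
As $\dot y_\alpha$ and $\dot y_\beta$ are forced to differ, the copy has a true extension that compares $y_\alpha$ and $y_\beta$.
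This extension is a state of $V$. Rename it back and omit the levels $\ge j$ to get the required extension of $\fp$.

Thus a family as in the statement exists in $V[C][A]$, where $\kappa$ is regular.
Consequently, in $W$, a maximal such family with this root and this isomorphism type has size $\kappa$.
\end{proof}

\begin{lemma}\label{edge}
Let $\fp=((U,\Gamma,a),p)$ be a $\theta$-state, and let $\ell=(j+1,\ve,\eta,x,B)$ be a link with root $\rho$ such that $a\Vdash\ell\in\Gamma$. Suppose that:
\begin{itemize}
\item $B$ consists of $\beth_{j+1}$ many $j$-items that occur in $\fp^{<j}$ and are disjoint outside $\rho$;
\item $(\iota_0,\ve)\in p$ for some $\iota_0$ that is isomorphic over $\rho$ to the members of $B$;
\item $a$ mentions $x$, and $p$ compares $c_x$ with $c_{x'}$ whenever $x'$ is the source of an edge in $p$ whose link is akin to $\ell$.
\end{itemize}
Then some extension of $\fp$ contains an edge $(\ell,\iota)$.
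\end{lemma}
\begin{proof}
List the edges in $p$ whose links are akin to $\ell$ in increasing order of the reals $c_{x'}$.
If some of them precede $c_x$, let $\iota'$ be the item of the last one that does.
If the list is nonempty and none precedes $c_x$, let $\iota'$ be the item of the first one, and interchange $\pi_0$ and $\pi_1$ below.
If the list is empty, let $\iota':=\iota_0$. In all cases, $(\iota',\ve)\in\sigma:=\sigma^p_j$.

Let $s$ be a closed set of $\fp^{<j}$ of size $\le\beth_j$ that contains the points of $\sigma$ and of the atoms of $\fp^{<j}$.
Put $\fp_0:=\fp^{<j}\rest s$, so that $(\fp_0,\sigma)\in\cG_j$ by Lemma~\ref{basic}(2). Choose $\iota\in B$ with $t_\iota\cap s=\rho$.
Apply $\clB(\cG_j)$ to a fan $\langle\pi_0,\pi_1\rangle$ of $\fp_0$ over $\rho$. We get $(\fr,\pi_0\sigma\cup\pi_1\sigma)\in\cG_j$ with
$r\vdash\ve\pi_0y_{\iota'}<\ve\pi_1y_{\iota'}$.

Next, take a fan $\langle\psi_0,\psi_1\rangle$ of $\fr$ over $\rho$ such that $\psi_0\circ\pi_0$ is the identity on $s$, $\psi_1\pi_1\iota'=\iota$, and all other points of the two copies lie outside $U$.
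The sum of the systems of $\fp^{<j}$, $\psi_0\fr$ and $\psi_1\fr$ is a frame for this fan.
By $\clA(\cG_j)$ and (R2), some $\fq$ extends all three states and has $(\fq,\sigma\cup\{(\iota,\ve)\})\in\cG_j$.

By \eqref{box}, $q$ places $\ve y_\iota$ on the correct side of $\ve y_{\iota'}$.
As $q\supseteq\psi_1\pi_1p_0$, it also locates $y_\iota$ in every interval in which $p$ locates $y_{\iota'}$.
So it places $\ve y_\iota$ correctly with respect to all other edges in the list.
Add to $\fq$ the links and atoms of $\fp$ of levels $j$ and $j+1$, together with $(\iota,\ve)$ and $(\ell,\iota)$.
The result is a $(j+2)$-state below $\fp^{<j+2}$, and Lemma~\ref{basic}(1) finishes the proof.
\end{proof}

\begin{thm}\label{reals}
$\mathbb P$ forces that every set of $\kappa$ many reals contains a copy of $X$ or of $X^*$.
\end{thm}
\begin{proof}
Let $\fp$ be a true $\theta$-state, and let $\langle\dot y_\alpha\mid\alpha<\kappa\rangle$ name an injective sequence of reals.
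Apply Lemma~\ref{items} with a $j$ above the levels of all atoms of $p$, and let $\iota_0$ be one of the resulting items.
By Lemma~\ref{true}(1), we may assume that $\iota_0$ occurs in $\fp^{<j}$.
By (R3), Lemma~\ref{basic}(1) and Lemma~\ref{true}(2), we may then extend $\fp$ so that $(\iota_0,\ve)\in p$ for some $\ve$.

Partition the items into sets $B_\xi$, for $\xi<\kappa$, each of size $\beth_{j+1}$. We need these sets to lie in $V$, so we choose them as follows.
The family found in the proof of Lemma~\ref{items} lies in $V[C]$, and hence its small subsets lie in $V$.
So, in $W$, a maximal collection of sets $B\in V$ of size $\beth_{j+1}$, whose items together are as in that lemma and are isomorphic to $\iota_0$ over its root, has size $\kappa$.
Let the $B_\xi$ enumerate such a collection.

The tuples $\ell_\xi:=(j+1,\ve,\eta,\xi,B_\xi)$ form a thin set of links, since a point is the source of at most one of them and lies outside the root in the items of at most one.
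Let $\eta$ be given by (E1).

Fix $\xi<\kappa$. We claim that the conditions that contain an edge on $\ell_\xi$ are dense below $p$.
If a true extension of $\fp$ has no such edge, then by (E1), none of its edges with label $\eta$ has source $\xi$.
By Lemma~\ref{true}(1), and after adding Cohen atoms from $A$, it satisfies the hypotheses of Lemma~\ref{edge}.
These hypotheses persist when further Cohen atoms are added, so Lemma~\ref{true}(2) proves the claim.

Now let $G\ni p$ be generic. For each $\xi$, choose an edge $(\ell_\xi,\iota)\in\bigcup G$, and let $f(c_\xi):=\dot y_\alpha[G]$, where $y_\iota$ is sound for $\dot y_\alpha$.
By (S4), $\ve f$ is strictly increasing on $X$.
\end{proof}

\section{Cuts}\label{sec7}

\begin{thm}\label{cuts}
$\mathbb M*\dot{\mathbb P}$ forces that every linear order of size $\kappa$ contains a copy of $\kappa$, of $\kappa^*$, or of a set of $\kappa$ many reals.
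\end{thm}

The proof establishes an instance of the approximation property \cite{Ham03} for a generic embedding.
Let $\dot L$ name a linear ordering of $\kappa$. Take an elementary submodel of a large $H_\chi$ that has size $\kappa$, is closed under ${<}\kappa$-sequences, includes $\kappa$, and contains all of our objects.
Let $M$ be its transitive collapse, and denote collapsed objects by bars. Note that $\bar{\mathbb T}=\mathbb T$.
By weak compactness \cite{Hau91}, there is an elementary $e:M\to N$ with critical point $\kappa$, where $N$ is transitive and closed under ${<}\kappa$-sequences.

Put $\mathbb B:=\mathbb M*\dot{\mathbb P}$. By the $\kappa$-cc, $\bar{\mathbb B}$ embeds completely into $\mathbb B$, and via $e$ into $e(\bar{\mathbb B})$. The same holds for the collapse of $\mathbb T*\dot{\mathbb Q}$.
So a generic for $\mathbb B$ induces a $V$-generic $G\s\bar{\mathbb B}$ such that $L\in M[G]$, and $M[G]$ is closed under ${<}\kappa$-sequences in $V[G]$.
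Let $G^*\s e(\bar{\mathbb B})$ be $V$-generic with $e[G]\s G^*$. Lift $e$ to $e:M[G]\to N[G^*]$, and consider the cut
$$b:=\{\gamma<\kappa\mid\gamma<_{e(L)}\kappa\}.$$

\begin{lemma}\label{approx}
If $b\cap u\in V[G]$ for every small $u\in V$, then $b\in V[G]$.
\end{lemma}
\begin{proof}
Write $e(\mathbb T)=\mathbb T\times\mathbb T'$, where $\mathbb T'$ has the coordinates $\ge\kappa$.
Force over $V[G^*]$ with the quotient from Fact~\ref{mitchell} to get a generic $C\times C'$.
This quotient is the product of a suborder of $\mathbb T$ that lies in $V[G]$ and a suborder of $\mathbb T'$.

The embedding lifts to $e:M[C]\to N[C\times C']$. Let $\mathbb Q^*:=e(\bar{\mathbb Q})$, and identify $\bar{\mathbb Q}$ with its pointwise image in $\mathbb Q^*$.
On small objects, $e$ acts by renaming the points, so the conditions of $\bar{\mathbb Q}$ have their points in $\Lambda:=e[\bar\lambda]$.
The models $M[C]$ and $N[C\times C']$ are closed under small sequences in $V_1:=V[C\times C']$. So Lemma~\ref{q} applies in $V_1$ to both posets.
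Maximal antichains of $\bar{\mathbb Q}$ are therefore small, and $\bar{\mathbb Q}$ is a complete suborder of $\mathbb Q^*$ in $V_1$.
Let $K^*\s\mathbb Q^*$ and $K\s\bar{\mathbb Q}$ be the induced $V_1$-generics.

\begin{claim}
$b\in V_1[K]$.
\end{claim}
\begin{why}
Work in $V_1$, with closed sets and $\fe$ understood in the sense of $\mathbb Q^*$.
Every small subset of $\Lambda$ is covered by a closed subset of $\Lambda$. So $Z\cap\Lambda$ is closed whenever $Z$ is.
Let $\varphi$ be an injection on $e(\bar\lambda)$ that fixes $\Lambda$ pointwise and sends all other points outside $e(\bar\lambda)$.

Suppose that some condition forces that $\dot b\notin V_1[\dot K]$, while $\dot b\cap u\in V_1[\dot K]$ for all small $u$.
Below it, recursively choose for each $\xi<\theta$ an ordinal $\nu_\xi<\kappa$, a $\bar{\mathbb Q}$-name $\dot b_\xi$, and conditions $q_\xi\in\bar{\mathbb Q}$ and $p^0_\xi,p^1_\xi\in\mathbb Q^*$, such that:
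\begin{itemize}
\item both $p_\xi^0$ and $p_\xi^1$ force that $\dot b\cap\{\nu_\zeta\mid\zeta<\xi\}=\dot b_\xi$;
\item $p^0_\xi\Vdash\nu_\xi\notin\dot b$ and $p^1_\xi\Vdash\nu_\xi\in\dot b$;
\item $p^0_\xi\le q_\xi$, and every extension of $q_\xi$ in $\bar{\mathbb Q}$ is compatible with $p^1_\xi$.
\end{itemize}
Let $Z_\xi$ be a closed set for which $\fp^0_\xi:=\fe(Z_\xi,p^0_\xi)$ and $\fp^1_\xi:=\fe(Z_\xi,p^1_\xi)$ are states, and let $s_\xi:=Z_\xi\cap\Lambda$.

By Lemma~\ref{q}(2) for $\bar{\mathbb Q}$, the state of some condition of $\bar{\mathbb Q}$ extends a copy of $\fp^0_\xi$ over $s_\xi$.
That condition contains $q_\xi$, so it is compatible with $p^1_\xi$. Thus a single state extends both $\fp^1_\xi$ and this copy of $\fp^0_\xi$.
Carry a $2$-fan of this state over $s_\xi$, and look at the copy of $\fp^0_\xi$ in its first member and the copy of $\fp^1_\xi$ in its second.
After renaming, we have a state $\fr_\xi$ that extends $\varphi\fp^0_\xi$, $\fp^1_\xi$ and the sum of their systems.
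We take all other points of $\fr_\xi$ to be new, and distinct for distinct $\xi$.

By Corollary~\ref{merge}, there are $\xi<\zeta$ such that $\fr_\xi$ and $\fr_\zeta$ merge.
Let $\mathcal A\s\bar{\mathbb Q}$ be a maximal antichain that decides whether $\nu_\xi\in\dot b_\zeta$. Let $Z$ be a closed set that covers $Z_\xi$, $Z_\zeta$ and the points of $\mathcal A$.
The systems $\fe(Z)$ and $\varphi\fe(Z)$ and those of $\fr_\xi$ and $\fr_\zeta$ have a sum. So some state $\fr$ extends $\fr_\xi$, $\fr_\zeta$, $\fe(Z)$ and $\varphi\fe(Z)$.
As $\mathcal A$ is maximal in $\mathbb Q^*$, Lemma~\ref{q}(2) allows us to extend $\fr$ so that it contains some $q\in\mathcal A$.

Apply Lemma~\ref{q}(2) to $\fr$ over $Z$. It shows that $q$, $p^1_\xi$ and $p^1_\zeta$ have a common extension in $\mathbb Q^*$, so $q\Vdash\nu_\xi\in\dot b_\zeta$.
Now apply it to a renaming of $\fr$ that takes $\varphi[Z]$ back to $Z$. This renaming fixes $q$.
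So $q$, $p^0_\xi$ and $p^0_\zeta$ have a common extension, and $q\Vdash\nu_\xi\notin\dot b_\zeta$. The two conclusions are incompatible.
\end{why}

The next claim combines Mitchell's coding of a Cohen real \cite{Mit73} with a splitting argument as in \cite{Ung12}.

\begin{claim}
$b\in V[C][K]$.
\end{claim}
\begin{why}
First, $c_\kappa\notin V[C][K]$, whatever the generics. Indeed, every real of $V[C][K]$ lies in $M[C][K]$ and is fixed by the lift of $e$ to that model.
If $c_\kappa$ were such a real, then by elementarity it would equal $c_\alpha$ for some $\alpha<\kappa$.

Work in $V[C]$, where $\bar{\mathbb Q}$ is $\theta$-cc and $\mathbb T'$ is ${<}\theta$-closed.
By the previous claim, $b$ has a $(\bar{\mathbb Q}\times\mathbb T')$-name $\dot b'$. Suppose that the present claim fails.
Then there are $d\in\mathbb T'$, $q_0\in\bar{\mathbb Q}$ and $p^*\supseteq q_0$ such that $(q_0,d)$ forces $\dot b'\notin V[C][\dot K]$,
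and $(d,p^*)$ is a condition of $\mathbb T'*\dot{\mathbb Q}^*$ that forces $\dot b=\dot b'$ and the hypothesis of the lemma.

Every $d'\le d$ has extensions $d_0,d_1$ with the following property: there is a maximal antichain below $q_0$, for each of whose elements $q$ there is a $\nu_q$ such that $(q,d_0)$ and $(q,d_1)$ decide ``$\nu_q\in\dot b'$'' in opposite ways.
To see this, build the antichain one element at a time, while decreasing $d_0$ and $d_1$.
Given a $q$ incompatible with the elements chosen so far, find $q'\le q$, an ordinal $\nu$, and two extensions of $d_0$ that, together with $q'$, decide ``$\nu\in\dot b'$'' differently.
Extend $(q',d_1)$ to decide this statement, and keep the extension of $d_0$ that disagrees.
By the $\theta$-cc, the process stops in fewer than $\theta$ steps.

Iterating, build a tree $\langle d_s\mid s\in{}^{<\omega}2\rangle$ below $d$ in which $d_{s^\smallfrown0}$ and $d_{s^\smallfrown1}$ split $d_s$ in this way.
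Let $u$ be the small set of all the ordinals $\nu_q$ used.
Define $d^*\le d$ by letting $d^*(\xi)$ name $\bigcup_nd_{c_\kappa\rest n}(\xi)$. This is legitimate, since $\xi\ge\kappa$.

Consider generics $C'\ni d^*$ and $K^*\ni p^*$, and the $G^*$ that they induce.
For each $n$, the condition $d_{c_\kappa\rest n}$ belongs to the quotient determined by $G^*$.
So $C'$ can be exchanged for a generic that contains $d_{c_\kappa\rest n}$ without changing $G^*$ or $C$, and hence without changing $K$ or $b$.
It follows that $b$ agrees with every decision made by a pair $(q,d_{c_\kappa\rest n})$ with $q\in K$.
Therefore $c_\kappa$ can be computed, digit by digit, from $K$, the tree and $b\cap u$.
All three are in $V[C][K]$, contrary to the first paragraph.
\end{why}

Finally, $V[C][K]=V[G][C]$, and $C$ is generic over $V[G^*]$ for a poset in $V[G]$.
So every set of ordinals in $V[G][C]\cap V[G^*]$ lies in $V[G]$. In particular, $b$ does.
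\end{proof}

\begin{proof}[Proof of Theorem~\ref{cuts}]
By Lemma~\ref{approx}, one of the following holds.

$\br$ There is a small $u\s\kappa$ in $V$ with $b\cap u\notin V[G]$.
Let $\mathcal C$ be the set of all cuts $\{\gamma\in u\mid\gamma<_L\alpha\}$ for $\alpha<\kappa$.
If $\mathcal C$ had size less than $\kappa$, then we would have $b\cap u\in e(\mathcal C)=\mathcal C$.
So $\kappa$ many points of $L$ determine distinct cuts of $u$.
In the final model $u$ is countable, so these points form a suborder of $L$ that embeds into $\mathbb R$.

$\br$ $b\in V[G]$. For $\beta<\kappa$, the set $b\cap\beta$ is in $M[G]$ and is fixed by $e$.
By elementarity, there is an $\alpha\in[\beta,\kappa)$ with $\{\gamma<\beta\mid\gamma<_L\alpha\}=b\cap\beta$.
So in $V[G]$ there is an increasing sequence of ordinals $\langle\alpha_\xi\mid\xi<\kappa\rangle$ such that, for $\xi<\zeta$, $\alpha_\xi<_L\alpha_\zeta$ iff $\alpha_\xi\in b$.
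Its terms in $b$ are $<_L$-increasing, and the others are $<_L$-decreasing. One of the two subsequences has length $\kappa$.
\end{proof}

\section{The basis}\label{sec8}

\begin{proof}[Proof of Theorems \ref{thma} and \ref{thmb}]
Force with $\mathbb M*\dot{\mathbb P}$. Corollary~\ref{cards} gives the cardinal structure.
By Theorem~\ref{cuts}, a linear order of size $\kappa$ that contains neither $\kappa$ nor $\kappa^*$ contains a copy of a set of $\kappa$ many reals.
By Theorem~\ref{reals}, it then contains $X$ or $X^*$. This proves Theorem~\ref{thmb}.
For Theorem~\ref{thma}, let $\theta=\mu$ be any inaccessible below the weakly compact cardinal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmc}]
A finite basis exists at $\aleph_0$, and it is consistent at $\aleph_1$ by \cite{Moo06}.
For $2\le n<\omega$, Theorem~\ref{thmb} with $\mu:=\theta^{+(n-2)}$ gives a finite basis at $\aleph_n$.
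By the theorem of Shelah quoted in the introduction, there is none at $\aleph_{\omega+1}$.
\end{proof}

Three questions are not settled here.
The first is whether three elements can suffice at $\aleph_2$; our method keeps $X$ increasing, so it does not identify $X$ with $X^*$.
The second is whether there can be a finite basis at all the $\aleph_n$ simultaneously.
The third is the exact strength of a finite basis at $\aleph_2$, which lies between a Mahlo cardinal and a weakly compact one.

\end{document}
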